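\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HL}{\operatorname{M}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\begin{document}
\title{The three term return times theorem for all exponents above one}
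\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rudolph's three term version of Bourgain's Return Times Theorem holds for $f_i\in L^{p_i}$ whenever $p_1,p_2,p_3>1$. This contains the two term theorem for all $p,q>1$. For an arbitrary number of terms we obtain the range $p_i>1$, $\sum 1/p_i<3$. In each case we also prove the associated maximal inequality.
\end{abstract}
\maketitle

\section{Introduction}

A return times theorem says that a typical orbit of one dynamical system supplies weights which are good for the pointwise ergodic theorem in all other systems at once. For bounded functions such statements have qualitative proofs. For unbounded functions the issue is a maximal inequality with an unusual feature: each function may be chosen after the starting points of the earlier orbits are known. We prove this inequality for three functions, assuming only that each has a moment of some order larger than one.

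A \emph{system} $(X,\mu,\tau)$ is a standard probability space with an invertible measure preserving transformation. We call a tuple $(p_1,\dots,p_s)$ of exponents in $[1,\infty]$ \emph{universal} if the following holds. For every system $X_1$ and $f_1\in L^{p_1}(X_1)$, almost every $x_1\in X_1$ is such that for every system $X_2$ and $f_2\in L^{p_2}(X_2)$, almost every $x_2\in X_2$ is such that $\dots$ for every system $X_s$ and $f_s\in L^{p_s}(X_s)$, the averages
\[
\frac1N\sum_{n=0}^{N-1}f_1(\tau_1^nx_1)\cdots f_s(\tau_s^nx_s)
\]
converge for almost every $x_s\in X_s$. The exceptional set of $x_i$ may not depend on the later systems.

\begin{theorem}[Bourgain \cite{Bo} for $s=2$, Rudolph \cite{Ru} for all $s$]\label{t:rudolph}
The tuple $(\infty,\dots,\infty)$ is universal.
\end{theorem}

Another proof is given in \cite{ZK}. By H\"older's inequality the theorem extends to $\sum1/p_i\le1$, whereas Assani, Buczolich and Mauldin \cite{ABM} showed that $(1,1)$ is not universal. The first universal pairs beyond H\"older's range were found by time-frequency analysis.

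\begin{theorem}[Demeter, Lacey, Tao and Thiele \cite{DLTT}]\label{t:dltt}
The pair $(p,q)$ is universal if $p>1$ and $q\ge2$.
\end{theorem}

\begin{theorem}[Demeter \cite{De}; see also \cite{NOT}]\label{t:dem}
The pair $(p,q)$ is universal if $p,q>1$ and $\frac1p+\frac1q<\frac32$.
\end{theorem}

The inequality behind Theorem \ref{t:dem}, together with H\"older's, gives the range $p_i>1$, $\sum1/p_i<3/2$ for any number of terms. We know of no larger range in the literature. Assani and Presser \cite{AP} ask for the true range, and the natural guess is the following.

\begin{question}\label{q}
Is every tuple with $p_1,\dots,p_s>1$ universal?
\end{question}

The threshold $3/2$ also appeared for the bilinear maximal function, where Alves and Grafakos \cite{AG} have recently removed it by ideas from additive combinatorics. The case $s=3$ of Question \ref{q} has two further difficulties. The first is in the quantifiers: a two term theorem applied on $X_1\times X_2$ produces an exceptional set of $x_1$ which depends on $f_2$. The second is that quadratic phases matter, since $e^{i\alpha n^2}e^{-i\alpha(y+n)^2}$ is a character whose frequency the third function can match once $y$ is known. Even a complete two term theorem gives only $\sum1/p_i<2$ through H\"older's inequality.

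We answer Question \ref{q} affirmatively for $s\le3$. The statements are in Section \ref{s:main}.

\section{Notation and conventions}

Write $e(t)=e^{2\pi it}$. For $\xi\in\mathbb R/\Z$ let $\|\xi\|$ be its distance to $0$, and put $\val\xi=\lfloor\log_2(1/\|\xi\|)\rfloor$, with $\val0=\infty$. For a function $g$ on a system $(Y,\nu,\sigma)$ put $g^y(n)=g(\sigma^ny)$.

Most of the work takes place on $\G=\Z/2^{k_*+5}\Z$, where $g^y(t)=g(y+t)$. A \emph{scale} is an integer $0\le k\le k_*$. Intervals are arcs of $\G$ or $\G$ itself. Averages are written $\E$, and $L^p$ norms and densities refer to normalized counting measure. Convolutions and $\ell^2$ norms are not normalized. The Hardy--Littlewood maximal operator is $\HL$.

Fix a smooth even function $\phi$, nonincreasing on $[0,\infty)$, with $1_{[-1,1]}\le\phi\le1_{(-2,2)}$. Put
\[
\phi_k(t)=2^{-k}\phi(2^{-k}t),\qquad B_k=\{t:|t|<2^{k+1}\},\qquad
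\langle u,v\rangle_k=\sum_t\phi_k(t)u(t)v(t).
\]
A \emph{family} $w=(w_k)$ has one function on $\G$ for each scale, and a single function is regarded as a constant family. For a set $\cA$ of functions let
\[
\|w\|_{\cA}=\max_k\sup_{\theta\in\cA}|\langle w_k,\theta\rangle_k|,\qquad
\cM(w)=\sup_{|h|\le1}\E_z\max_k|\langle w_k,h^z\rangle_k|.
\]

\begin{definition}
A \emph{selection} $\Lambda$ assigns a set of scales $\Lambda(y)$ to each $y\in\G$. Its \emph{cost} is $\sum|I|/|\G|$, summed over the dyadic intervals $I$ such that $\log_2|I|\in\Lambda(y)$ for some $y\in I$. It has \emph{width} at most $K$ if, for each $y$, at most $K$ scales $k$ lie in $\Lambda(y')$ for some $y'$ with $|y'-y|\le2^{k+2}$.
\end{definition}

\begin{remark}\label{r:prune}
The cost is at most the width. Conversely, a selection of cost $K$ acquires width at most $K/\eta$ when it is emptied on a suitable set of density $O(\eta)$. Indeed, let $n(y)$ be the count in the definition of width, with $2^{k+3}$ in place of $2^{k+2}$. Then $\E n=O(K)$. Empty $\Lambda$ where $n>K/\eta$. The count at any $y$ is then at most $n(y')$, where $y'$ is a surviving witness for the smallest scale counted.
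\end{remark}

No constant depends on $k_*$. The constants in $\lesssim$ may depend on parameters named $p,m,A,A'$. In contrast, \emph{an exponent written $O(1)$ is absolute, and an exponent written $O_m(1)$ depends only on $m$}. In Sections \ref{s:third}--\ref{s:chain} the numbers $\eta,\delta$ are assumed small in terms of these parameters, so constants can be absorbed into their powers.

\section{Main results and an outline of the argument}\label{s:main}

\begin{theorem}\label{t:main}
Let $s\ge1$ and $1<p_1,\dots,p_s\le\infty$, with $\sum1/p_i<3$. Then $(p_1,\dots,p_s)$ is universal. In particular, every pair and every triple of exponents larger than $1$ is universal.
\end{theorem}

To state the maximal inequality, define recursively for sequences $w$
\[
R_\emptyset(w)=\sup_N\frac1N\sum_{n=0}^{N-1}|w(n)|,\qquad
R_{q_1,\dots,q_j}(w)=\sup_{(Y,\nu,\sigma)}\ \sup_{\|g\|_{q_1}\le1}\int R_{q_2,\dots,q_j}(wg^y)\,d\nu(y).
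\]
These functionals are homogeneous, countably subadditive and monotone in $|w|$. By Fatou's lemma they are lower semicontinuous for the product topology, so the integrands are measurable.

\begin{theorem}\label{t:max}
Under the hypotheses of Theorem \ref{t:main}, $R_{p_1,\dots,p_s}(1)<\infty$. In particular, for all $p_1,p_2,p_3>1$,
\[
\Big\|\sup_{Y,\,\|g\|_{p_2}\le1}\Big\|\sup_{Z,\,\|h\|_{p_3}\le1}\Big\|\sup_N\frac1N\sum_{n=0}^{N-1}|f^x(n)g^y(n)h^z(n)|\Big\|_{L^1_z}\Big\|_{L^1_y}\Big\|_{L^1_x}\le C_{p_1,p_2,p_3}\|f\|_{p_1}.
\]
\end{theorem}

Both theorems are deduced from an inequality on cyclic groups.

\begin{theorem}\label{t:finite}
Let $\kappa>0$ and $0<\alpha,\beta,\gamma\le1$. For $x,y\in\G$ let $f,g_x,h_{x,y}:\G\to[0,1]$ have means at most $\alpha,\beta,\gamma$ respectively. Then
\[
\E_{x,y,z}\max_k\sum_t\phi_k(t)f(x+t)g_x(y+t)h_{x,y}(z+t)\le C_\kappa(\alpha\beta\gamma)^{1-\kappa}.
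\]
\end{theorem}

\begin{remark}
For $s\le3$ the only tuples left out are those containing the exponent $1$. For $s\ge4$ we have not been able to settle Question \ref{q} when $\sum1/p_i\ge3$. Our method would need higher order versions of Proposition \ref{p:second} and Lemma \ref{l:induct}.
\end{remark}

The proof of Theorem \ref{t:finite} has two parts. The first limits the number of scales that matter, and the second uses positivity, at a loss which is polylogarithmic in that number. Alves and Grafakos \cite{AG} follow the same plan for the bilinear maximal function, though we use none of their results.

The first part, Sections \ref{s:models}--\ref{s:chain}, treats bounded functions. We approximate $f$ on all scales by a variational form of the decomposition into a structured and a uniform part (compare \cite{Go}). The structured functions are averages of translates of other functions, like the almost periodic functions of \cite{Ta}. The averaging variables make martingale estimates available even though $x$ is fixed. These variables may be concentrated on sets of polynomially small density. Much as in \cite{CS}, this makes the exceptional sets very small while hardly increasing the complexity, so that the approximations can be summed. The outcome is that the scales may be taken from a selection in $y$ of polynomial width.

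The second part, Sections \ref{s:cover}--\ref{s:moments}, bounds the moments of the function dual to $f$. Each moment is a weighted count of triangles. We estimate it by decomposing bipartite graphs into spread pieces, an idea taken from Kelley and Meka \cite{KM} and from \cite{AFKLM}. Here the decomposition has to be valid on all scales simultaneously.

\section{From the maximal inequality to convergence}

\begin{proof}[Theorem \ref{t:max} implies Theorem \ref{t:main}]
Write $R_j=R_{p_{j+1},\dots,p_s}$. Call a sequence $w$ \emph{$s$-good} if its Ces\`aro averages converge. For $j<s$, call it \emph{$j$-good} if, for every bounded function $g$ on every system, $wg^y$ is $(j+1)$-good for almost every $y$. Call $w$ \emph{$j$-approximable} if $R_j(w)<\infty$ and $R_j(w-w_i)\to0$ for some $j$-good sequences $w_i$. By Theorems \ref{t:rudolph} and \ref{t:max}, the sequence $1$ is $0$-approximable.

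Let $w$ be $j$-approximable and $g\in L^{p_{j+1}}$. Choose bounded $g_i$ converging to $g$ in this space. Then
\[
\int R_{j+1}(wg^y-w_ig_i^y)\,d\nu(y)\le R_j(w)\|g-g_i\|_{p_{j+1}}+R_j(w-w_i)\|g_i\|_{p_{j+1}}\to0.
\]
Passing to a subsequence, we see that $wg^y$ is $(j+1)$-approximable for almost every $y$. Finally, an $s$-approximable sequence has convergent averages.
\end{proof}

\section{Transfer from cyclic groups}

We show that Theorem \ref{t:finite} implies Theorem \ref{t:max}. We may assume that all $p_i$ are finite, and, by adding constant functions, that $s\ge3$.

\subsection{Three terms}
Put $\Psi^K_\emptyset(w)=\max_{k\le K}2^{-k}\sum_{n<2^k}|w(n)|$. Define $\Psi^K_{\gamma_1,\dots,\gamma_j}$ by the same recursion as $R$, but with the constraints $0\le g\le1$ and $\int g\le\gamma_1$. Define $\Psi^{K,\G}_{\gamma_1,\dots,\gamma_j}$ likewise, using only the rotation on $\G$ and the constraint $\E g\le2\gamma_1$. All these are $1$-Lipschitz functions of $(w(n))_{n<2^K}$ in the maximum norm.

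We claim that, for each $\epsilon>0$ and all large $\G$, we have $\Psi^K_{\gamma_1,\dots,\gamma_j}\le\Psi^{K,\G}_{\gamma_1,\dots,\gamma_j}+\epsilon$ on $[0,1]^{2^K}$. We induct on $j$. By compactness it suffices to treat one $w$. Choose a nearly optimal $g$, and fill $\G$ with independent samples of the block $(g^y(n))_{n<|\G|^{1/2}}$. By the law of large numbers this yields functions on $\G$ whose empirical distributions of blocks of length $2^K$ converge weakly to the law of $(g^y(n))_{n<2^K}$. The induction hypothesis now gives the claim.

Since $\phi_k\ge2^{-k}$ on $[0,2^k)$, Theorem \ref{t:finite} gives $\Psi^K_{\alpha,\beta,\gamma}(1)\le C_\kappa(\alpha\beta\gamma)^{1-\kappa}$. By monotone convergence we may take $K=\infty$, and $R_\emptyset\le2\Psi^\infty_\emptyset$. If $\|g\|_p\le1$, then $|g|\le\sum_{i\ge0}2^{i+1}g_i$, where $g_0=1$ and $g_i=1_{|g|>2^i}$ for $i\ge1$, so that $\int g_i\le2^{-ip}$. Hence, for small $\kappa$,
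\[
R_{p_1,p_2,p_3}(1)\le C_\kappa\sum_{i,j,l\ge0}2^{i+j+l}\,2^{-(1-\kappa)(ip_1+jp_2+lp_3)}<\infty.
\]

\subsection{More terms}
Choose $\theta_i\in(1/p_i,1]$ with $\sum\theta_i=3$. The vector $(\theta_i)$ is a convex combination $\sum\lambda_T1_T$ of indicators of three element sets. Thus $|f_i|=\prod_{T\ni i}(|f_i|^{1/\theta_i})^{\lambda_T}$. Apply H\"older's inequality in $n$, and then in each of the integrals, starting with the innermost. This gives
\[
R_{p_1,\dots,p_s}(1)\le\prod_TR_{(p_i\theta_i)_{i\in T}}(1)^{\lambda_T}<\infty .
\]

\section{Models}\label{s:models}

Let $\cE$ be the set of unimodular multiples of characters of $\G$. A \emph{dictionary} is a compact set of pairs $(\theta,\Theta)$ of functions on $\G$ with $\Theta\ge\max(1,|\theta|^2)$. It must be invariant under translation, under conjugation of $\theta$, and under multiplication of $\theta$ by elements of $\cE$. We often refer to a pair by its first entry, and $\Theta=1$ unless it is specified. Besides $\cE$ we use three dictionaries.
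\begin{itemize}
\item $\cQ$ consists of the functions $\E_ug(u+t)\chi_u(t)$ with $|g|\le1$ and $\chi_u\in\cE$.
\item $\cR(H)$ consists of the functions $\E_za(z)b(z+t)$ with $|a|\le H$, $\E|a|\le1$ and $|b|\le1$.
\item $\cS(H,H')$ consists of the pairs
\[
\theta(t)=\E_{y,z}q(y)a_y(z)g(y+t)b_y(z+t),\qquad
\Theta(t)=1+\E_{y,z}q(y)|a_y(z)||b_y(z+t)|^2,
\]
where $0\le q\le H'$, $\E q\le1$, $|a_y|\le H$, $\E|a_y|\le1$, $|g|\le1$ and $\|b_y\|_2\le1$.
\end{itemize}
A \emph{model} over $\cA$ is a family $w_k=\sum_{i:\,k\le j_i}c_i\theta_i$, given by a finite list of coefficients $c_i\ge0$, functions $\theta_i\in\cA$ and scales $j_i$. Its \emph{mass} is $\sum c_i$.

We will use four elementary facts.
\begin{enumerate}
\item[(F1)] The Fourier coefficients of $\E_za(z)b(z+t)$ have absolute sum at most $\|a\|_2\|b\|_2$.
\item[(F2)] If $|a|\le H$ and $\E|a|\le1$, then $\E|aV|\le H^{1/p}\|V\|_p$ for all $V$.
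\item[(F3)] The product of elements of $\cR(H)$ and $\cR(H')$ lies in twice the convex hull of $\cR(HH')$. Indeed, it equals $\E_u\E_z(aa'^u)(z)(bb'^u)(z+t)$, and we normalize the $u$th term by $1+\E|aa'^u|$.
\item[(F4)] Let $Z$ be an interval of length $2^k$. For $t\in B_k$ we have $\E_{z\in Z}a(z)b(z+t)=8\,\E_z\tilde a(z)\tilde b(z+t)$, where $\tilde a,\tilde b$ are the $2^{k+3}$-periodic extensions of $a1_Z$ and $b1_{Z+B_k}$.
\end{enumerate}

\begin{lemma}\label{l:model}
Let $\cA$ be a dictionary, $|f|\le1$ and $0<\eta\le1/2$. There is a finite list of $c_i\ge0$, $(\theta_i,\Theta_i)\in\cA$ and intervals $I_i$ with the following properties. Define the models $F_x$ and the function $V$, which bounds their masses, by
\[
F_{x,k}=\sum_{i:\,x+B_k\subset I_i}c_i\theta_i^x,\qquad V=\sum_ic_i1_{I_i}.
\]
Then for all $p<\infty$:
\begin{enumerate}
\item[(a)] $\|V\|_p\lesssim\eta^{-42}$ and $\E\sum_ic_i1_{I_i}\Theta_i\lesssim\eta^{-42}$.
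\item[(b)] $|\langle f^x-F_{x,k},\theta\rangle_k|\lesssim\eta\max_{|I|\ge2^k}\E_I\Theta$ for all $x$, $k$ and $(\theta,\Theta)\in\cA$.
\item[(c)] If $\cA=\cE$ and $|h|\le1$, then $\big\|\E_z\max_k|\langle f^x-F_{x,k},h^z\rangle_k|\big\|_{L^p_x}\lesssim\eta$.
\item[(d)] If $\cA=\cQ$ and $|g|\le1$, then $\big\|\E_y\|(f^x-F_x)g^y\|_{\cE}\big\|_{L^p_x}\lesssim\eta$.
\end{enumerate}
\end{lemma}

We call $F_x$ the model of $f$ at $x$ with accuracy $\eta$.

\begin{proof}
Put $\epsilon=\eta^3$ and $\delta=\eta^{36}$, and fix a translate of the dyadic grid. For each grid interval $I$ minimize
\[
\E_I\big(|f-P|^2+2\delta\Sigma\big)
\]
over nonnegative combinations $(P,\Sigma)$ of pairs from $\cA$. The minimum $E_I\le1$ is attained, at a combination $(P_I,\Sigma_I)$ whose coefficients sum to at most $\E_I\Sigma_I\le1/(2\delta)$. The first variation gives
\begin{equation}\label{e:first}
|\E_I(f-P_I)\theta|\le\delta\,\E_I\Theta\qquad\text{for }(\theta,\Theta)\in\cA.
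\end{equation}
By convexity, the value at any other $(P,\Sigma)$ is at least $E_I+\E_I|P-P_I|^2$.

Declare $\G$ a stopping interval. The children of a stopping interval $T$ are the maximal grid intervals $I\subset T$ with $\E_I|P_I-P_T|^2>\epsilon^2$. They satisfy $\sum|I|(E_I+\epsilon^2)\le|T|E_T$. By iteration, the stopping intervals strictly inside $T$ have total length at most $\epsilon^{-2}|T|$. The John--Nirenberg inequality then gives $\|\sum_T1_T\|_p\lesssim\epsilon^{-2}$.

Let $T(I)$ be the smallest stopping interval containing $I$. Then $P_{T(I)}=\sum_{T\supset I}(P_T-P_{T^+})$, where $T^+$ is the stopping parent of $T$ and $P_{\G^+}=0$. We list the terms of $P_T$ and $-P_{T^+}$ with the interval $T$, and average the lists over all translates of the grid. This proves (a).

Moreover, $F_{x,k}$ is the average over the grids of $P^x_{T(I)}$, where $I$ is the smallest grid interval containing $x+B_k$. The ratio $\varrho=2^{-k}|I|$ exceeds $u$ for a proportion $O(1/u)$ of the grids. Let $S$ be the maximum in (b). The Fourier coefficients of $2^k\phi_k$ have bounded absolute sum. So \eqref{e:first} and Cauchy--Schwarz give
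\[
|\langle f^x-P^x_{T(I)},\theta\rangle_k|\lesssim\big(\min(\varrho\delta,\varrho^{1/2})+\varrho^{1/2}\epsilon\big)S\lesssim\varrho^{3/4}(\delta^{1/2}+\epsilon)S.
\]
Averaging over the grids proves (b).

For (c) let $\cB_\lambda$ be the set of unimodular multiples of $h^\lambda$, and for (d) let $\cB_\lambda=g^\lambda\cE$. In both cases $\E_\lambda\psi_\lambda$ lies in the convex hull of $\cA$ for every choice of $\psi_\lambda\in\cB_\lambda$; for (c) this is (F1). For a fixed grid put
\[
[u]_{I,\lambda}=\sup_{\psi\in\cB_\lambda}\max_{I'\subset I}|\E_I1_{I'}u\psi|,\qquad
\Xi(x,\lambda)=\max_{I\ni x}[f-P_{T(I)}]_{I,\lambda},
\]
where $I$ is a grid interval and $I'$ is any subinterval. Expand $1_{I'}$ in characters of period $|I|$. The coefficients are bounded by $1$, and the part with indices larger than $n$ in absolute value has $L^2(I)$ norm $O(n^{-1/2})$. So \eqref{e:first} gives $\E_\lambda[f-P_I]_{I,\lambda}\lesssim n\delta+n^{-1/2}$, which is $O(\delta^{1/3})$ for the best $n$.

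Partition each stopping interval $T$ into its children and the remaining singletons. For a piece $J$, let $\hat J$ be its dyadic parent in the first case and $J$ itself in the second. Then $T(\hat J)=T$. Put $\Psi_{T,\lambda}=\sum_J[f-P_{\hat J}]_{\hat J,\lambda}1_J\le1_T$. Every $I$ with $T(I)=T$ is a union of pieces, so $\Xi\lesssim\epsilon+\max_T\HL\Psi_{T,\lambda}$. For $p\ge2$, the Fefferman--Stein inequality \cite{FS} gives
\[
\|\E_\lambda\Xi\|_p\lesssim\epsilon+\Big\|\Big(\E_\lambda\sum_T\Psi_{T,\lambda}^2\Big)^{1/2}\Big\|_p\lesssim\epsilon+\delta^{1/6}\epsilon^{-1}\lesssim\eta^3.
\]
Finally, $2^k\phi_k$ is an average of indicators of intervals. Hence for $\psi\in\cB_\lambda$
\[
|\langle f^x-P^x_{T(I)},\psi^x\rangle_k|\lesssim\min(\varrho\,\Xi,\varrho^{1/2})\le\eta^{-2}\,\Xi(x,\lambda)+\varrho^{1/2}1_{\varrho>\eta^{-2}}.
\]
The last term has average $O(\eta)$ over the grids, for each $x$ and $k$. This proves (c) and (d).
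\end{proof}

\section{Selecting scales in the third variable}\label{s:third}

A family $w$ is \emph{$(\eta,K)$-tame} if for every $|h|\le1$ there is a selection $\Lambda$ of cost at most $K$ such that
\[
\E_z\max_k|\langle w_k,h^z\rangle_k|\le\eta+\E_z\max_{k\in\Lambda(z)}|\langle w_k,h^z\rangle_k|.
\]
If $w$ is $(\eta,K)$-tame, then $w'$ is $(\eta+2\cM(w-w'),K)$-tame. The point of the next lemma is that the exponent in the cost does not depend on $A$.

\begin{lemma}\label{l:tame}
A model $w$ over $\cR(\eta^{-A})$ of mass at most $1/\eta$ is $(O(\eta),\eta^{-O(1)})$-tame.
\end{lemma}

\begin{proof}
In each term $\E_ua(u)b^u$ of $w$, replace $b^u$ by the model of $b$ at $u$ over $\cE$ with accuracy $\eta^4$. Apply Lemma \ref{l:model}(a),(c) and (F2) with $p=A$. We obtain a model $P$ over $\cE$, of mass at most $M=\eta^{-O(1)}$, with $\cM(w-P)\le\eta$. It suffices to treat $P$.

Let the terms of $P$ have coefficients $c_i$, frequencies $\xi_i$ and scales $j_i$. Consider the vectors
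\[
v_k(z)=\Big(c_i1_{k\le j_i}\sum_t\phi_k(t)e(\xi_i(z+t))h(z+t)\Big)_i\in\ell^1.
\]
Then $\langle P_k,h^z\rangle_k$ is the value at $v_k(z)$ of a functional of norm one which does not depend on $k$. The variational inequality for ergodic averages \cite{Bo,JKRW} states that the $3$-variation of the sequence $n\mapsto\E_{|t|<n}u(z+t)$ has $L^2_z$ norm $O(\|u\|_2)$. The same holds for $k\mapsto\phi_k*u$, since $\phi_k=-\int_1^2\phi'(\sigma)2^{-k}1_{|t|<\sigma2^k}\,d\sigma$ and each kernel in this integral has sum $2\sigma+O(2^{-k})$. So the $3$-variation of $k\mapsto v_k(z)$ has mean $O(M)$.

We also have $\|v_k(z)-v_k(z')\|\lesssim M2^{-k}|z-z'|$. Hence there are $\tilde v_k$, constant on dyadic intervals of length $\gtrsim2^k\eta/M$, with $\|v_k-\tilde v_k\|\le\eta$. For each $z$ select $k_*$. Then, as $k$ decreases, select $k$ whenever $\tilde v_k(z)$ differs by more than $3\eta$ from its value at the last selected scale. Stop after $\lceil(M/\eta)^6\rceil$ selections. This selection has cost $O((M/\eta)^7)$.

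If the limit is reached at $z$, the variation there is $\gtrsim M^2/\eta$. This happens with density $O(\eta/M)$, so these $z$ contribute $O(\eta)$. At every other $z$, each $v_k(z)$ is within $5\eta$ of a selected one.
\end{proof}

\begin{lemma}\label{l:small}
If $w$ is $(\eta,K)$-tame and $H\ge\max(1,K)$, then $\cM(w)\le\eta+16\|w\|_{\cR(H)}$.
\end{lemma}

\begin{proof}
Let $E_k$ be disjoint sets on which the maximum over $\Lambda(z)$ is attained at $k$. For a dyadic interval $Z$ of length $2^k$, (F4) gives
\[
\sum_{z\in Z\cap E_k}|\langle w_k,h^z\rangle_k|\le8\big(|Z\cap E_k|+|Z|/H\big)\|w\|_{\cR(H)}.
\]
Sum over $k$ and over the intervals $Z$ meeting $E_k$.
\end{proof}

\section{Selecting scales in the second variable}\label{s:second}

For a function $u$ define
\[
\|u\|_{k,H}=\sup_a2^{-k/2}\|a*(\phi_ku)\|_{\ell^2},
\]
where $a$ is supported in an interval of length $2^k$, $|a|\le H$ and $\sum|a|\le2^k$. Then
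\begin{equation}\label{e:compare}
\|w\|_{\cR(H)}\lesssim\max_k\|w_k\|_{k,H}\le H^{1/2}\|w\|_{\cE}.
\end{equation}
For the first inequality, split the variable $z$ in the definition of $\cR(H)$ into intervals $Z$ of length $2^k$, divide $a1_Z$ by $1+\E_Z|a|$, and apply Cauchy--Schwarz. The second follows from Plancherel's theorem.

Fix an integer $m\ge2$. For a family $w$ write $\hat w_k(\zeta)=\sum_t\phi_k(t)w_k(t)e(-\zeta t)$.

\begin{definition}
A scale $k'\le k$ is a \emph{$(\delta,r)$-substitute} for $k$, relative to $w$, if $|\hat w_k(\zeta)-\hat w_{k'}(\zeta)|\le\delta$ whenever $\zeta=\zeta_1+\dots+\zeta_j$, $0\le j<m$, and each $\zeta_i$ is a frequency of $\G$ with $|\hat w_l(\zeta_i)|\ge\delta$ for some $l\ge k+r$.
\end{definition}

\begin{proposition}\label{p:second}
Let $v$ be a model over $\cS(\delta^{-1},\delta^{-A})$ of mass at most $1/\delta$, and let $|g|\le1$. There are a selection $\Lambda$ of cost $\delta^{-O_m(1)}$ and an integer $r=r(m,\delta)\lesssim\log(1/\delta)$ such that, for $y$ outside a set of density $O(\delta)$, the family $w=vg^y$ has the following property. Every scale $k$ has a $(\delta,r)$-substitute $k'\in\Lambda(y)$ which also satisfies
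\begin{equation}\label{e:stable}
\|w_k\|_{k,H}\lesssim\|w_{k'}\|_{k',H}+\delta\qquad(1\le H\le1/\delta).
\end{equation}
\end{proposition}

We will approximate $w$ by trigonometric polynomials. The next lemma shows that the scales at which their frequencies separate hardly depend on $y$.

\begin{lemma}\label{l:val}
Let $T$ be a dyadic interval and $0<\epsilon<1$. Let $(X,Y)$ be a random pair of functions $\G\to\mathbb R/\Z$, and let $\lambda$ be uniform in $\G$ and independent of $(X,Y)$. There is a set $\Lambda_T$ of $O(\epsilon^{-3})$ scales such that, for all but a proportion $2\epsilon$ of the $y\in T$,
\[
\mathbb P\big(\val(X(y+\lambda)+Y(\lambda))\in\Gamma\big)\le2\epsilon
\]
for every interval of scales $\Gamma$ disjoint from $\Lambda_T$.
\end{lemma}

\begin{proof}
By absorbing a random translation into $(X,Y)$, we may take $\lambda$ uniform in $[0,|T|)$. Take $n=\lceil\epsilon^{-2}\rceil$ further independent copies $\lambda_i$ of $\lambda$, and put
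\[
u=y+\lambda,\qquad d=\|X(u)+Y(\lambda)\|,\qquad d_*=\min_i\|X(u)+Y(\lambda_i)\|.
\]
Let $T'=T+[0,|T|)$. For uniform $y\in T$, the law of $(u,\lambda)$ is at most twice the uniform law on $T'\times[0,|T|)$. By symmetry the event $d<d_*$ then has probability at most $2/(n+1)$. So it has conditional probability at most $\epsilon$ for all but a proportion $2\epsilon$ of the $y$.

If $d_*\le d\le2d_*$, then $\val d$ is within $1$ of $\val d_*$. For each $y$, the law of the latter is at most twice its law for $u$ uniform in $T'$. If $d>2d_*$, then $\val d$ is within $1$ of $\val(Y(\lambda)-Y(\lambda_i))$ for some $i$. Thus, on the event $d\ge d_*$, the law of $\val d$ is dominated by a measure of total mass $O(n)$ which does not depend on $y$. Choose $\Lambda_T$ so that each complementary interval has measure at most $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:second}]
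\emph{Step 1: trigonometric models.} Each term of $v$ has the form $\E_uq(u)g_0^u\rho_u$. By (F1), the Fourier coefficients of $\rho_u$ have absolute sum at most $\delta^{-1/2}$. Expand $\rho_u$, and replace $g_0^u$ by the model of $g_0$ at $u$ over $\cQ$ with accuracy $\delta^7$. By Lemma \ref{l:model}(a),(d) and (F2) with $p=A$, this gives a model $v'$ over $\cQ$, of mass $\delta^{-O(1)}$, with $\E_y\|(v-v')g^y\|_{\cE}\le\delta^4$.

Write $v'_k=\sum_{k\le j_i}c_i\E_ug_i^u\chi_{i,u}$, where $\chi_{i,u}$ has frequency $\xi_i(u)$. Then
\[
v'_kg^y=\sum_{k\le j_i}c_i\,\E_\lambda(g_i^\lambda g)^y\chi_{i,y+\lambda}.
\]
Replace $(g_i^\lambda g)^y$ by the model of $g_i^\lambda g$ at $y$ over $\cE$ with accuracy $\delta^3$, and let $V_{i,\lambda}$ be the associated function from Lemma \ref{l:model}. Call the resulting model $P^{(y)}$. Its terms are indexed by triples $\omega=(i,\lambda,i')$, where $i'$ runs over the list for $g_i^\lambda g$. The term $\omega$ has a coefficient $c_\omega$ independent of $y$ and a frequency $\xi_i(y+\lambda)+\xi_\omega$. It is present at scale $k$ exactly when $k\le j_i$ and $y+B_k\subset I_\omega$.

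For a suitable $M=\delta^{-O(1)}$ we have $\sum c_i\le M$ and $\E\sum c_\omega1_{I_\omega}\le M$. Outside a set of $y$ of density $O(\delta)$ we also have
\begin{equation}\label{e:goody}
\|w-P^{(y)}\|_{\cE}\le\delta^2,\qquad\sum_ic_i\,\E_\lambda V_{i,\lambda}(y)^2\le M.
\end{equation}
Let $r$ be least with $2^r\ge M^2\delta^{-5}$, and put $\epsilon=2^{-mr}$.

\emph{Step 2: the scales at which terms appear.} Let $j_\omega(y)$ be the largest scale at which $\omega$ is present at $y$, if there is one. Let $\mathcal D_\omega$ be the set of dyadic intervals $I$ containing a point $y$ with $2^{j_\omega(y)}=|I|$. Such an $I$ lies in $I_\omega$, and $j_\omega$ is within $1$ of $\log_2|I|$ throughout $I$. So each point lies in at most three members of $\mathcal D_\omega$.

Put $n_I=\sum_{\omega:\,I\in\mathcal D_\omega}c_\omega$. Call a dyadic interval $T$ a \emph{top} if $|T|=2^{k_*}$ or if
\[
\Big\lfloor\epsilon^{-1}\sum_{I\supset T}n_I\Big\rfloor>\Big\lfloor\epsilon^{-1}\sum_{I\supsetneq T}n_I\Big\rfloor.
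\]
The tops have total length at most $(1+3M/\epsilon)|\G|$. If $T$ is the smallest top containing $y$ with $|T|\ge2^k$, then $P^{(y)}_k$ is obtained from $P^{(y)}_{\log_2|T|}$ by adding terms of total mass at most $\epsilon$.

\emph{Step 3: relations between frequencies.} Let $T$ be a top containing a point that satisfies \eqref{e:goody}, and let $\Omega_T=\{\omega:T\subset I_\omega\}$. This set has mass at most $M$, and it contains all terms of $P^{(y)}_{\log_2|T|}$ for $y\in T$. The terms in $\Omega_T$ with given $(i,\lambda)$ have mass $c_iV_{i,\lambda,T}/|\G|$, where $V_{i,\lambda,T}\le\min_TV_{i,\lambda}$.

Put $K=M^m/\epsilon$. The terms with $V_{i,\lambda,T}>K$ have mass at most $M/K$. The mass distribution of the others is at most $MK$ times a probability distribution under which $i$ and $\lambda$ are independent and $\lambda$ is uniform. Take $j+1\le m$ independent samples from this distribution, with frequencies $\xi^{(0)},\dots,\xi^{(j)}$ at $y$. Condition on the indices $i$ and on the differences of the $\lambda$'s, and draw $\xi_\omega$ in advance for each sample and each value of $\lambda$. Then $\xi^{(0)}-\xi^{(1)}-\dots-\xi^{(j)}$ takes the form $X(y+\lambda)+Y(\lambda)$.

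Apply Lemma \ref{l:val} for each $0\le j<m$, with the parameter $\delta\epsilon(MK)^{-m}$. We obtain a set $\Lambda_T$ of $\delta^{-O_m(1)}$ scales such that
\begin{equation}\label{e:relations}
\sum\big\{c_{\omega_0}\cdots c_{\omega_j}:\ \omega_0,\dots,\omega_j\in\Omega_T,\ \val(\xi^{(0)}-\xi^{(1)}-\dots-\xi^{(j)})\in\Gamma\big\}\lesssim\epsilon
\end{equation}
for every interval of scales $\Gamma$ disjoint from $\Lambda_T$. The exceptional points $y$, for all tops together, have density $O(\delta)$.

Let $\Lambda_0(y)$ consist of $0$ and, for each such top $T\ni y$, of $\log_2|T|$ and the smaller elements of $\Lambda_T$. Let $\Lambda(y)$ consist of the scales within $2r$ of $\Lambda_0(y)$. This enlargement multiplies the cost by at most $(4r+1)2^{2r}$, so $\Lambda$ has cost $\delta^{-O_m(1)}$.

Fix a nonexceptional $y$. If $k\in\Lambda(y)$, take $k'=k$. Otherwise let $\Gamma$ be the maximal interval of scales which contains $k$ and misses $\Lambda_0(y)$, and take $k'=\min\Gamma+r$. Then
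\[
k'\in\Lambda(y),\qquad r\le k'\le k-r,\qquad[k'-r,k+r]\subset\Gamma.
\]
Let $T$ be as at the end of Step 2, and put $P=P^{(y)}_{\log_2|T|}$. Then \eqref{e:relations} applies to $\Gamma$ and the terms of $P$, and $\|P^{(y)}_l-P\|_\infty\le\epsilon$ for $l=k,k'$.

\emph{Step 4: $k'$ is a substitute.} The Fourier transform of $\phi_l$ at $\xi$ is $O((1+2^l\|\xi\|)^{-1})$, and it equals $\int\phi+O(2^l\|\xi\|+2^{-l})$. Let $R$ be a large constant multiple of $M/\delta$. If $|\hat w_l(\zeta_i)|\ge\delta$ with $l\ge k+r$, then the terms of $P$ with frequency within $R2^{-k-r}$ of $\zeta_i$ have mass $\gtrsim\delta$. If $|\hat w_k(\zeta)-\hat w_{k'}(\zeta)|>\delta$, then the terms of $P$ whose frequency has distance from $\zeta$ in $[2^{-k}/R,\,R2^{-k'}]$ have mass $\gtrsim\delta$. If all this happened with $\zeta=\zeta_1+\dots+\zeta_j$, the sum in \eqref{e:relations} would be $\gtrsim\delta^m$. This is impossible, since $\epsilon\le\delta^{5m}$.

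\emph{Step 5: proof of \eqref{e:stable}.} By \eqref{e:compare} and \eqref{e:goody} it suffices to prove it for $P$. Let $a$ be admissible for $\|P\|_{k,H}$ and supported in $[0,2^k)$. Split this interval into intervals $Z$ of length $2^{k'}$, choose $z_Z\in Z$, and put $Q_Z(u)=\E_{z\in Z}a(z)P(u-z)$. Then
\begin{equation}\label{e:blocks}
a*(\phi_kP)(u)=\sum_Z2^{k'}\phi_k(u-z_Z)Q_Z(u)+O(M2^{-r})1_{B_{k+1}}(u).
\end{equation}
The polynomial $Q_Z$ has the frequencies of $P$, with coefficients at most $H$ times as large. Expand $\E_J|Q_Z|^2$ for an interval $J\subset B_{k+2}$ of length $2^{k'}$. For a pair of frequencies with $\val(\xi-\xi')>k+r$, the average of $e((\xi-\xi')u)$ over $J$ is $1+O(2^{-r})$. For a pair with $\val(\xi-\xi')<k'-r$ it is $O(2^{-r})$. The remaining pairs have mass $O(\epsilon)$ by \eqref{e:relations}. So $\E_J|Q_Z|^2$ is independent of $J$, up to $O(H^2M^22^{-r})=O(\delta^2)$.

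On $Z$ we have $Q_Z=(a1_Z)*(\phi_{k'}P)$. Therefore, for every $J$,
\[
(\E_J|Q_Z|^2)^{1/2}\le(1+\E_Z|a|)\|P\|_{k',H}+O(\delta).
\]
Insert this in \eqref{e:blocks} and use the triangle inequality.
\end{proof}

\section{Reduction to few scales}\label{s:chain}

\begin{proposition}\label{p:chain}
Let $|f|\le1$ and $|g_x|\le1$ for $x\in\G$, and put $W_{x,y}=f^xg_x^y$. There are selections $\Lambda_x$ of cost $\eta^{-O_m(1)}$ and an integer $r\lesssim\log(1/\eta)$ such that, for $(x,y)$ outside a set of density $O(\eta)$:
\begin{enumerate}
\item[(i)] $W_{x,y}$ is $(O(\eta),\eta^{-O(1)})$-tame;
\item[(ii)] relative to $W_{x,y}$, every scale has an $(\eta,r)$-substitute in $\Lambda_x(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We make a construction for each small $\eta$ and then sum over $\eta,\eta/2,\eta/4,\dots$. Put $H=H_\eta=\eta^{-A}$ and $H'=\eta^{-A'}$. The absolute constants $A$ and $A'$ will be chosen in that order. Let $F^\eta_x$ be the model of $f$ at $x$ over $\cS(H,H')$ with accuracy $\eta$. Its mass is at most $\eta^{-43}$ outside a set of $x$ of density $O(\eta)$.

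\emph{Step 1: a model for $W_{x,y}$.} In each term $\theta_i$ replace $b_y$ by $b_y1_{|b_y|\le\eta^{-88}}$. By Jensen's inequality this changes $\theta_i$ by at most $\eta^{44}\Theta_i^{3/4}$. The resulting change in $F^\eta_{x,k}$ has $L^1(\phi_k)$ norm
\[
\lesssim\eta^{44}\sum_ic_i1_{I_i}(x)\HL\big(1_{I_i}\Theta_i^{3/4}\big)(x)
\]
for every $k$. By Lemma \ref{l:model}(a) and the boundedness of $\HL$ on $L^{4/3}$, this is at most $\eta$ outside a set of $x$ of density $O(\eta)$.

Fix a nonexceptional $x$ and write $g=g_x$. The truncated model has mass at most $M=\eta^{-131}$, with terms $\E_uq(u)g_0^u\rho_u$, where now $\rho_u\in\cR(H)$. Multiply it by $g^y$, and replace $g_0^ug^y$ by the model of $g_0g^{y-u}$ at $u$ over $\cR(H^2)$ with accuracy $\eta/M$. By (F3) and Lemma \ref{l:model}(b), the result is a model $W^\eta$ over $\cR(H^3)$ with
\begin{equation}\label{e:Weta}
\|F_x^\eta g^y-W^\eta\|_{\cR(H)}\lesssim\eta.
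\end{equation}
To average its mass over $y$, fix $y-u$ and use Lemma \ref{l:model}(a) and (F2) with $p=A'$. We find that the mass is at most $\eta^{-O(1)}$ outside a set of $y$ of density $O(\eta)$.

By Lemma \ref{l:tame}, both $W^\eta$ and $W^{\eta/2}-W^\eta$ are then $(O(\eta),\eta^{-C})$-tame, with $C$ independent of $A$ and $A'$. We fix $A=C$.

\emph{Step 2: consecutive models are close.} Let $v=F_x^{\eta/2}-F_x^\eta$, and let $Y$ be an interval of length $2^k$. We claim that
\begin{equation}\label{e:single}
\|v_kg^y\|_{k,H}\lesssim\eta\quad\text{for all but at most $|Y|/H'$ points }y\in Y.
\end{equation}
Indeed, let $Y'\subset Y$ with $|Y'|\ge|Y|/H'$. By duality,
\[
\E_{y\in Y'}\|v_kg^y\|_{k,H}=\big\langle v_k,\ \E_{y\in Y'}\E_{0\le z<2^k}\,a_y(z)g^yb_y^z\big\rangle_k
\]
for some admissible $a_y$ and some $b_y$ with $\sum|b_y|^2\le2^k$. By (F4) in both variables, the test function equals $64\theta$ on $B_k$, where $(\theta,\Theta)\in\cS(H,H')$ and $\Theta$ has period $2^{k+3}$ and mean at most $2$. By Lemma \ref{l:model}(b) the right side is $O(\eta)$, which proves \eqref{e:single}.

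Apply Proposition \ref{p:second} to $v$, with $m=2$ and $\delta=\eta^{A+44}$. The selection has cost at most $\eta^{-C'}$, with $C'$ independent of $A'$. We fix $A'=C'+1$. Then, outside a set of $y$ of density $O(\eta)$, the bound \eqref{e:single} holds at all selected scales. By \eqref{e:stable} and \eqref{e:compare},
\begin{equation}\label{e:diff}
\|(F_x^{\eta/2}-F_x^\eta)g^y\|_{\cR(H)}\lesssim\eta.
\end{equation}
With \eqref{e:Weta} and Lemma \ref{l:small}, this gives $\cM(W^{\eta/2}-W^\eta)\lesssim\eta$.

\emph{Step 3: summation.} Discard the exceptional sets for all the accuracies $2^{-j}\eta$, $j\ge0$. Their total density is $O(\eta)$. Test Lemma \ref{l:model}(b) and \eqref{e:Weta} against characters. Since $\G$ is finite, both $F_{x,k}^{2^{-j}\eta}g^y$ and $W_k^{2^{-j}\eta}$ converge to $W_{x,y}$ wherever $\phi_k\ne0$. Summing the geometric series gives
\[
\cM(W_{x,y}-W^\eta)\lesssim\eta,\qquad\|W_{x,y}-F_x^\eta g^y\|_{\cE}\lesssim\eta.
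\]
The first bound proves (i). For (ii), use the second with $c\eta$ in place of $\eta$, where the constant $c$ is so small that the error is at most $\eta/4$. Then apply Proposition \ref{p:second} to $F_x^{c\eta}$, with $\delta=\eta^{A+44}$.
\end{proof}

Property (ii) does not say that the averages at the scales $k$ and $k'$ are close. For positive weights it nevertheless allows us to compare operator norms. For $0\le W\le1$ and a set of scales $\Lambda$, put $\mu_k=\phi_kW$ and
\[
\cU(W,\Lambda)=\sup\Big\{\Big\|\sum_{k\in\Lambda}\mu_k*e_k\Big\|_m:\ e_k\ge0,\ \sum_ke_k\le1\Big\}.
\]

\begin{lemma}\label{l:round}
Suppose that, relative to $W$, every scale $k$ has a $(\delta,r)$-substitute $k'\in\Lambda$. Let $E_k\subset\G$ be disjoint sets, empty unless $k$ lies in a fixed residue class modulo $r$. Suppose that the selection $z\mapsto\{k:z\in E_k\}$ has width at most $K$, where $K\ge1$. Then
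\[
\Big\|\sum_k\mu_k*1_{E_k}\Big\|_m\lesssim\cU(W,\Lambda)+K\delta^{1/m}.
\]
\end{lemma}

\begin{proof}
Put $U_k=\mu_k*1_{E_k}$, $U=\sum U_k$, $U_{>k}=\sum_{l>k}U_l$ and $U'=\sum\mu_{k'}*1_{E_k}$. Then $\|U'\|_m\le\cU:=\cU(W,\Lambda)$. By telescoping,
\[
U^m\lesssim\sum_kU_k^m+\sum_kU_kU_{>k}^{m-1}.
\]
The substitute property at $\zeta=0$ gives $\sum_t\mu_k(t)\le\cU+\delta$. So the first sum has mean at most $(\cU+\delta)^m$. The second has mean at most $\E\,U'U^{m-1}+\E|\Delta|$, where $\Delta=0$ off $\bigcup E_k$ and
\[
\Delta(z)=\sum_t(\mu_k-\mu_{k'})(t)\,U_{>k}(z+t)^{m-1}\qquad(z\in E_k).
\]
By H\"older's inequality it remains to show that $\E|\Delta|\lesssim K^m\delta$.

For a dyadic interval $I$ of length $2^l$ which meets $E_l$, put $U_I=\mu_l*1_{E_l\cap I}$. Its Fourier coefficients have absolute sum at most $\|\mu_l\|_{\ell^2}|I|^{1/2}\le2$. Write $U_I=U_I^\flat+U_I^\sharp$, where $U_I^\flat$ consists of the frequencies at which $|\hat W_l|\ge\delta$. Both parts are bounded by $2$, and $\|U_I^\sharp\|_{\ell^2}^2\le\delta^2|I|$.

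By the width hypothesis, only $O(K)$ of the functions $U_I$ contribute to $\Delta(z)$, and they have $l\ge k+r$. Expand the power. A product of $m-1$ functions $U_I^\flat$ contributes $O(\delta)$, by the substitute property. Hence
\[
|\Delta|\lesssim K^{m-1}\big(\delta+\max_I\HL U_I^\sharp\big).
\]
Finally, $\E\max_I(\HL U_I^\sharp)^2\lesssim\delta^2\sum|I|/|\G|\le\delta^2K$.
\end{proof}

\section{A covering lemma}\label{s:cover}

A \emph{square} or a \emph{cube} is a product of two or three dyadic intervals of the same length. A \emph{weight} on it is a tensor product $\omega$ of strictly positive functions $\omega_i$ of one variable, regarded as a measure. A function $E$ on a square $R$ is \emph{$(d,\delta)$-spread} for $\omega$ if
\begin{equation}\label{e:spread}
\int_{A\times B}(E-d)\,d\omega\le\delta\,\omega(R)\qquad\text{for all product sets }A\times B\subset R.
\end{equation}
The inequality then holds with any two $[0,1]$-valued functions in place of $1_A,1_B$. In particular, if $0<u,v\le1$ and $u\otimes v\ge1/\Delta$, then $E$ is $(d,\delta\Delta)$-spread for $(u\otimes v)\omega$.

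\begin{lemma}\label{l:cover}
Let $\omega$ be a weight on a square $R_0$, let $E:R_0\to[0,1]$, and let $0<\delta_0,\delta\le1/2$. Put $\ell=\lceil\log_2(1/\delta_0)\rceil$ and $\Delta=(\delta\delta_0)^{-5\ell}$. There is a finite set of \emph{cells} $\tau$, each with a square $R_\tau\subset R_0$, a number $d_\tau\in[\delta_0,2]$, functions $0<u_\tau,v_\tau\le1$ with $u_\tau\otimes v_\tau\ge1/\Delta$, and functions $E_{\tau,R}\ge0$ on the squares $R\subset R_\tau$, such that:
\begin{enumerate}
\item[(a)] $E=\sum_{\tau:\,R_\tau\supset R}E_{\tau,R}$ on each square $R\subset R_0$. Also, $u_\tau=v_\tau=1$ on the support of $E_{\tau,R}$, and $E_{\tau,R'}\le E_{\tau,R}$ on $R'\subset R$.
\item[(b)] $E_{\tau,R}$ is $(d_\tau,\delta)$-spread on $R$ for $\omega_\tau=(u_\tau\otimes v_\tau)\omega$.
\item[(c)] Let $\tilde E=\sum_\tau d_\tau(u_\tau\otimes v_\tau)1_{R_\tau}$. If $0\le\psi\le1$ depends on only one of the two variables, then $\int\tilde E\psi\,d\omega\lesssim\ell\int(E\psi+\delta_0)\,d\omega$.
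\item[(d)] $\int\tilde E^2\,d\omega\le\Delta^2\omega(R_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each cell $\tau$ starts with a function $E_\tau$ on $R_\tau$. The root has the data $R_0$, $E$, $d=\delta_0$ and $u=v=1$. Given $\tau$, go through the squares $R\subset R_\tau$ in order of decreasing size. On $R$ start with the restriction $E'$ of the function obtained on its dyadic parent, or with $E'=E_\tau$ if $R=R_\tau$.

While $E'$ is not $(d_\tau,\delta)$-spread on $R$ for $\omega_\tau$, choose $A\times B\subset R$ maximizing $\int_{A\times B}(E'-d_\tau)\,d\omega_\tau$. Create a child $\tau'$ with
\[
R_{\tau'}=R,\quad E_{\tau'}=E'1_{A\times B},\quad d_{\tau'}=2d_\tau,\quad
u_{\tau'}=u_\tau\max(1_A,\delta\delta_0),\quad v_{\tau'}=v_\tau\max(1_B,\delta\delta_0),
\]
and subtract $E_{\tau'}$ from $E'$. The support of $E'$ shrinks each time, so this stops. What remains is $E_{\tau,R}$. A cell with $d_\tau\ge1$ has no children, so there are at most $\ell$ generations after the root. In each generation the functions $E_\tau$ have sum at most $E$. Properties (a) and (b) hold by construction.

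Each of $A$ and $B$ has relative $\omega_\tau$-measure at least $\delta$. Hence $\omega_{\tau'}(R\setminus(A\times B))\le3\delta_0\,\omega_\tau(A\times B)$. By maximality, $E'$ has average at least $d_\tau$ on every row and every column of $A\times B$. Since $\omega_\tau=\omega$ on the support of $E'$, we get
\[
d_{\tau'}\int_R\psi\,d\omega_{\tau'}\le\int E_{\tau'}(2\psi+6\delta_0)\,d\omega.
\]
Summing over the cells gives (c).

For (d), note that the $\omega$-average of $E_{\tau'}$ over $R_{\tau'}$ is at least $\delta(\delta\delta_0)^{2\ell}$. If $\psi\ge0$ has dyadic maximal function $\psi^*$ with respect to $\omega$, it follows that
\[
\sum_{\tau'}\int_{R_{\tau'}}\psi\,d\omega\le\delta^{-1}(\delta\delta_0)^{-2\ell}\sum_{\tau'}\int E_{\tau'}\psi^*\,d\omega\le\ell\,\delta^{-1}(\delta\delta_0)^{-2\ell}\int\psi^*\,d\omega,
\]
where the sums omit the root. Now use $\tilde E\le2\sum1_{R_\tau}$, Doob's inequality and duality.
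\end{proof}

\begin{remark}\label{r:principal}
Let a function on a dyadic interval $J$ take values in $[\epsilon,1]$. Its \emph{principal intervals} are $J$ and, recursively, the maximal dyadic subintervals of a principal interval on which the average more than doubles. Each point lies in at most $1+\log_2(1/\epsilon)$ of them. We assign each dyadic $I\subset J$ to the smallest principal interval containing it. The average over $I$ is at most twice the average over that interval.
\end{remark}

\section{Moment estimates}\label{s:moments}

\begin{proposition}\label{p:moments}
Let $L\ge4$, and let $g_x,h_{x,y}:\G\to[0,L]$ have mean at most $1$. Let $\Lambda_x$ be selections of width at most $L$. Let $e_k(x,y,z)\ge0$ satisfy $\sum_ke_k\le1$ and vanish unless $k\in\Lambda_x(y)$. Put
\[
D_k(u)=\sum_x\phi_k(u-x)\,\E_{y,z}\,e_k(x,y,z)\,g_x(y+u-x)\,h_{x,y}(z+u-x).
\]
Then $\|\sum_kD_k\|_m\lesssim(\log L)^{O_m(1)}$.
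\end{proposition}

We regard $D_k$ as a function of $(y,z,w)\in\G^3$ by setting $u=w-y-z$. Then
\begin{equation}\label{e:D}
D_k\le2^{-k}\sum_x1_{B_k}(w-x-y-z)\,\E_{\mu,\nu}\;e_k\,g\,h,
\end{equation}
where, for fixed $x,\mu,\nu\in\G$, we abbreviate
\[
e_k=e_k(x,y+\mu,z+\nu),\qquad g=g_x(w-x-z+\mu),\qquad h=h_{x,y+\mu}(w-x-y+\nu).
\]
These are functions of $(y,z)$, $(z,w)$ and $(y,w)$ respectively, and $\E_\mu g\le1$, $\E_\nu h\le1$. Put
\[
\Phi_k^{(j)}=\sum_{k\ge k_1\ge\dots\ge k_j}D_{k_1}\cdots D_{k_j},\qquad\Phi_k^{(0)}=1.
\]
The proposition follows from the case $j=m$, $Q=\G^3$, $a=b=G=\omega_i=d=\epsilon=1$, $\delta'=1/L$ of the next lemma.

\begin{lemma}\label{l:induct}
For each $j\ge0$ there is $C_j$ such that, for every $0<\delta'\le1/L$, the following holds for some $\delta$ with $\exp(-C_j\log^{C_j}(1/\delta'))\le\delta\le\delta'$. Let $Q$ be a cube of side $2^k$, and let $\omega$ be a weight on $Q$ with $\epsilon\le\omega_i\le1$. Let $a(y,z)$, $b(y,w)$, $G(z,w)$ take values in $[0,1]$, and let $G$ be $(d,\delta)$-spread for $\omega_2\otimes\omega_3$, where $0\le d\le2$. Then
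\[
\int_Qab\,G\,\Phi_k^{(j)}\,d\omega\le C_j\log^{C_j}\Big(\frac1{\epsilon\delta'}\Big)\int_Q(d\,ab+\delta')\,d\omega.
\]
\end{lemma}

\begin{proof}
For $j=0$ take $\delta=\delta'$ and apply \eqref{e:spread} for each $y$. Now let $j\ge1$. We write $\lessapprox$ for an inequality up to a factor $C\log^C(1/(\epsilon\delta'))$, with $C$ depending only on $j$.

Put $\delta_0=\delta'/L$ and $\delta''=\delta_0^3/L^2$. Let $\delta_G$ be the number which the case $j-1$ provides for $\delta''$. Define in turn
\[
\delta_b=\delta''/\Delta_G,\qquad\delta_a=\delta_b/\Delta_b,\qquad\delta=(\delta_0/\Delta_a)^2,
\]
where $\Delta_G,\Delta_b,\Delta_a$ are the values of $\Delta$ in Lemma \ref{l:cover} for $\delta_0$ and $\delta_G,\delta_b,\delta_a$ respectively. The logarithms of all these numbers are bounded in absolute value by $C\log^C(1/\delta')$.

\emph{Step 1: cells which do not depend on $x$.} Apply Lemma \ref{l:cover} to $a$, with the weight $\omega_1\otimes\omega_2$ and the parameter $\delta_a$. For each cell $\tau$, and each cube in $Q$ with $(y,z)$-face $R_\tau$, apply it to $b$ on the $(y,w)$-face of that cube, with the weight $u_\tau\omega_1\otimes\omega_3$ and the parameter $\delta_b$. For each resulting cell $\tau'$ put
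\[
\Omega=u_\tau u_{\tau'}\omega_1\otimes v_\tau\omega_2\otimes v_{\tau'}\omega_3,
\]
and take the principal intervals of $\Omega_1$ in the $y$-side of $R_{\tau'}$.

Let $\sigma$ run over all choices of $\tau$, $\tau'$ and a cube $Q_\sigma$ whose $(y,z)$- and $(y,w)$-faces lie in $R_\tau$ and $R_{\tau'}$, and whose $y$-side is principal. Write $\Omega_\sigma=\Omega$ and $d_\sigma=d_\tau d_{\tau'}$, and let $\nu_\sigma$ be the average of $\Omega_1$ over that side. Let $\cT_\sigma$ be the set of cubes $Q'\subset Q_\sigma$ whose $y$-side is assigned to it. Denote by $a_{Q'}$ and $b_{Q'}$ the functions which $\tau$ and $\tau'$ attach to the faces of $Q'$. By Lemma \ref{l:cover}(a),
\begin{equation}\label{e:split}
ab\,\omega=\sum_{\sigma:\,Q'\in\cT_\sigma}a_{Q'}b_{Q'}\,\Omega_\sigma\qquad\text{on each cube }Q'\subset Q.
\end{equation}

We claim that
\begin{equation}\label{e:mass}
\sum_\sigma d_\sigma\int_{Q_\sigma}(G+\delta')\,d\Omega_\sigma\lessapprox\int_Q(d\,ab+\delta')\,d\omega.
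\end{equation}
By Remark \ref{r:principal}, the principal intervals cost a logarithm. Integrate in $z$ over the $z$-side of $R_\tau$, and apply Lemma \ref{l:cover}(c) for the cells $\tau'$ to the resulting function of $w$. The left side is then
\[
\lessapprox\int_Q\tilde a\,(bG+\delta')\,d\omega.
\]
Split $\tilde a$ at height $T=\Delta_a^2/\delta_0$. To the lower part apply the spreadness of $G$ for each $y$, and to the upper part apply Lemma \ref{l:cover}(d). This gives
\[
\int_Q\tilde a\,bG\,d\omega\le d\int_Q\tilde a\,b\,d\omega+(T\delta+\Delta_a^2/T)\,\omega(Q)=d\int_Q\tilde a\,b\,d\omega+2\delta_0\,\omega(Q).
\]
Now integrate in $w$, and apply Lemma \ref{l:cover}(c) for the cells $\tau$ to the resulting function of $y$ and to the function $1$. This proves \eqref{e:mass}.

\emph{Step 2: cells which depend on $x$.} Fix $\sigma,x,\mu$. Apply Lemma \ref{l:cover} to $Gg/L$ on the $(z,w)$-face of $Q_\sigma$, with the weight $\Omega_2\otimes\Omega_3$ and the parameter $\delta_G$. Each cell modifies $\Omega$ to a weight $\Omega'$ with $\Omega_1'=\Omega_1$. Subdivide the cells by the principal intervals of $\Omega_2'$, as in Step 1. We obtain indices $\rho$ with squares $R_\rho$, numbers $d_\rho$, averages $\nu_\rho$ of $\Omega_2'$, and sets $\cT_\rho$ of subsquares of $R_\rho$. They satisfy
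\begin{equation}\label{e:massG}
L\sum_\rho d_\rho\,(\Omega_2'\otimes\Omega_3')(R_\rho)\lessapprox\int(Gg+\delta')\,d\Omega_2\,d\Omega_3,
\end{equation}
the integral being over the face of $Q_\sigma$. We write $G_{Q'}$ for the function attached to the $(z,w)$-face of a cube $Q'$.

Call a cube $Q'=I_1\times I_2\times I_3$ of side $2^l$ \emph{relevant} for $\rho$ if $Q'\in\cT_\sigma$, $I_2\times I_3\in\cT_\rho$, some point of $Q'$ has $w-x-y-z\in B_l$, and $l\in\Lambda_x(y+\mu)$ for some $y\in I_1$. Relevant cubes exist for only $O(|Q_\sigma|^{1/3})$ values of $x$. For each $\rho$ they lie in $O(1)$ cubes $Q''=J_1\times J_2\times J_3\in\cT_\sigma$ with $J_2\times J_3=R_\rho$. Let $\cF$ be the set of relevant cubes in $Q''$. Since $\Phi_k^{(j)}=\sum_{l\le k}D_l\Phi_l^{(j-1)}$, \eqref{e:D} and \eqref{e:split} give
\begin{equation}\label{e:expand}
\int_Qab\,G\,\Phi_k^{(j)}\,d\omega\le L\sum_\sigma\sum_x\E_\mu\sum_\rho\sum_{Q''}X,
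\end{equation}
where
\[
X=\E_\nu\sum_{Q'\in\cF}2^{-l}\int_{Q'}(a_{Q'}e_l)(b_{Q'}h)\,G_{Q'}\,\Phi_l^{(j-1)}\,d\Omega'.
\]

\emph{Step 3: the estimate for one cell.} Put $N=\Omega'(Q'')/|J_1|=\nu_\rho\,\Omega_1(J_1)\,\Omega_3'(J_3)$. We show that
\begin{equation}\label{e:X}
X\lessapprox d_\sigma d_\rho N.
\end{equation}
For the weight $\Omega'$ and all cubes $Q'\subset Q''$, the functions $a_{Q'}$, $b_{Q'}$, $G_{Q'}$ are spread with the parameters $(d_\tau,\delta'')$, $(d_{\tau'},\delta'')$, $(d_\rho,\delta_G)$. By the width hypothesis, each point $(y,w)$ lies in the faces of $O(L)$ relevant cubes. Hence
\begin{equation}\label{e:pack}
\sum_{Q'\in\cF}2^{-l}\Omega'(Q')\le2\nu_\rho\sum_{Q'\in\cF}\Omega_1(I_1)\Omega_3'(I_3)\lesssim LN.
\end{equation}
Apply the induction hypothesis on each $Q'$ to $a_{Q'}e_l$, $b_{Q'}h/L$ and $G_{Q'}$. We get
\[
X\lessapprox d_\rho X'+L^2\delta''N,\qquad X'=\E_\nu\sum_{Q'\in\cF}2^{-l}\int_{Q'}a_{Q'}e_l\,b_{Q'}h\,d\Omega'.
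\]
Since $L^2\delta''=\delta_0^3\le d_\sigma d_\rho$, it suffices to show that $X'\lessapprox d_\sigma N$.

Call $y\in I_1$ \emph{bad} for $Q'$ if $\int_{I_2}a_{Q'}(y,\cdot)\,d\Omega_2'>2d_\tau\Omega_2'(I_2)$. By spreadness, the bad points have measure at most $(\delta''/\delta_0)\Omega_1(I_1)$. By \eqref{e:pack}, their total contribution to $X'$ is $O(L^2\delta''N/\delta_0)=O(d_\sigma N)$.

Now fix $y$ and $\nu$, and consider the cubes in $\cF$ for which $y$ lies in $I_1$ and is not bad. For each of their $z$-sides $I$ put $c_I=\int_Ia_{Q'}e_l\,d\Omega_2'$, which depends only on $I$. The functions $a_{Q'}$ decrease with the cube, and $\sum_le_l\le1$. So for each such $I$
\[
\sum_{I'\subset I}c_{I'}\le\int_Ia_{Q'}(y,\cdot)\,d\Omega_2'\le4d_\tau\nu_\rho|I|.
\]
Thus $(c_I)$ is a Carleson sequence. Let $F(w-x-y)=b_{Q''}(y,w)\,h\,\Omega_3'(w)1_{J_3}(w)$, so that $0\le F\le L$. On a relevant cube with $z$-side $I$ we have $w-x-y\in9I$ and $b_{Q'}\le b_{Q''}$. By the Carleson embedding, the contribution of $y$ and $\nu$ is at most
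\[
\sum_I\frac{c_I}{|I|}\sum_{9I}F\lesssim\sum_Ic_I\min_I\HL F\lesssim d_\tau\nu_\rho\sum_{J_2}\HL F\lessapprox d_\tau\nu_\rho\int_{J_3}(b_{Q''}h+\delta_0)\,d\Omega_3'.
\]
In the last step we integrated the weak type $(1,1)$ inequality between the heights $\delta_0\min\Omega_3'$ and $L$. Average over $\nu$, which removes $h$. Then integrate in $y$ and use the spreadness of $b_{Q''}$. The result is $\lessapprox d_\tau d_{\tau'}N$, which proves \eqref{e:X}.

\emph{Step 4: summation.} Since $Q''\in\cT_\sigma$, we have $N\le2\nu_\sigma(\Omega_2'\otimes\Omega_3')(R_\rho)$. Insert \eqref{e:X} in \eqref{e:expand} and use \eqref{e:massG}. Average over $\mu$, which removes $g$, and sum over the $O(|Q_\sigma|^{1/3})$ values of $x$. As $\nu_\sigma|Q_\sigma|^{1/3}$ is the $\Omega_1$-measure of the $y$-side of $Q_\sigma$, we arrive at the left side of \eqref{e:mass}. This completes the induction.
\end{proof}

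\section{Proof of Theorem \ref{t:finite}}

Fix an integer $m\ge2$ with $1/m<\kappa$, and let $\eta$ be a small constant multiple of $\alpha\beta\gamma$. Apply Proposition \ref{p:chain}(i) with this $\eta$, followed by Remark \ref{r:prune}. For $(x,y)$ outside a set of density $O(\eta)$, the maximum over $k$ may then be restricted to a selection in $z$ of width $K_1=\eta^{-O(1)}$, with an error $O(\eta)$ in the average over $z$.

Next apply Proposition \ref{p:chain}(ii) with $\delta=(\eta/K_1)^m$ in place of $\eta$, again followed by Remark \ref{r:prune}. We obtain selections $\Lambda_x$ of width $K_2=\eta^{-O_m(1)}$ and an integer $r\lesssim\log(1/\eta)$. Outside another set of $(x,y)$ of density $O(\eta)$, every scale has a $(\delta,r)$-substitute in $\Lambda_x(y)$.

For a nonexceptional pair $(x,y)$, linearize the maximum and split the scales into residue classes modulo $r$. H\"older's inequality and Lemma \ref{l:round} give
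\begin{equation}\label{e:last}
\E_z\max_k\langle W_{x,y},h_{x,y}^z\rangle_k\lesssim r\gamma^{1-1/m}\,\cU(W_{x,y},\Lambda_x(y))+r\eta.
\end{equation}
The left side never exceeds $4$, so the exceptional pairs contribute $O(\eta)$ to its mean.

By duality, for suitable $e_k$ and some $h'_{x,y}\ge0$ with $\|h'_{x,y}\|_{m/(m-1)}\le1$,
\[
\cU(W_{x,y},\Lambda_x(y))=\E_z\sum_{k\in\Lambda_x(y)}e_k(x,y,z)\sum_t\phi_k(t)f(x+t)g_x(y+t)h'_{x,y}(z+t).
\]
Put $L=(K_2/\eta)^m$. The part of $h'_{x,y}$ above height $L$ has mean at most $L^{-1/(m-1)}$. Since $|\Lambda_x(y)|\le K_2$, it contributes $O(\eta)$. To the remaining part and to $g_x/\beta$ we apply Proposition \ref{p:moments}. This gives
\[
\E_{x,y}\,\cU(W_{x,y},\Lambda_x(y))\le\beta\,\E\Big(f\sum_kD_k\Big)+O(\eta)\lesssim\alpha^{1-1/m}\beta\,(\log L)^{O_m(1)}.
\]
With \eqref{e:last}, the left side in Theorem \ref{t:finite} is
\[
\lesssim(\alpha\beta\gamma)^{1-1/m}\big(\log(1/\eta)\big)^{O_m(1)}\le C_\kappa(\alpha\beta\gamma)^{1-\kappa}.
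\]
This proves Theorem \ref{t:finite}, and with it Theorems \ref{t:max} and \ref{t:main}. \qed

\end{document}
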